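\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\BV}{\mathbb V}\newcommand{\BW}{\mathbb W}\newcommand{\BE}{\mathbb E}
\newcommand{\CN}{\mathcal N}\newcommand{\CM}{\mathcal M}\newcommand{\CZ}{\mathcal Z}
\newcommand{\CO}{\mathcal O}\newcommand{\CE}{\mathcal E}\newcommand{\CD}{\mathcal D}
\newcommand{\CS}{\mathcal S}\newcommand{\CG}{\mathcal G}\newcommand{\CL}{\mathcal L}
\newcommand{\CP}{\mathcal P}\newcommand{\sS}{\mathscr S}\newcommand{\fd}{\mathfrak d}
\newcommand{\one}{\mathbf 1}\newcommand{\bx}{\mathbf x}\newcommand{\Ob}{\overline O}
\newcommand{\U}{\mathrm U}\newcommand{\red}{\mathrm{red}}
\newcommand{\Den}{\mathrm{Den}}\newcommand{\pDen}{\partial\mathrm{Den}}
\newcommand{\Lt}{\otimes^{\mathbb L}}
\DeclareMathOperator{\Int}{Int}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}\DeclareMathOperator{\Lie}{Lie}
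\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Herm}{Herm}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\title{Kudla--Rapoport cycles at arbitrary level, without correction terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F/F_0$ be a quadratic extension of $p$-adic fields, ramified or not, with $p$ odd. We construct integral models for the whole tower of unitary Rapoport--Zink spaces of signature $(1,n-1)$. They carry special divisors which depend linearly and Hecke-equivariantly on an arbitrary Schwartz function, and which are the Kudla--Rapoport divisors at self-dual level. We prove that the intersection number of $n$ such divisors is the central derivative of the corresponding weighted local density, with no correction terms. This extends the theorem of Li and Zhang to every level.
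\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Kudla's arithmetic Siegel--Weil formula \cite{Kud} predicts that central derivatives of Siegel Eisenstein series are intersection numbers of special divisors. The Eisenstein series depends on a Schwartz function, which may be arbitrary. The special divisors on the generic fiber are also defined for every Schwartz function. To compare the two at a finite place, however, one needs integral models of these divisors.

For an unramified extension and the characteristic function of a self-dual lattice, Kudla and Rapoport \cite{KR1,KR2} defined such models and conjectured a local identity. Li and Zhang proved it \cite[Theorem 3.4.1]{LZ}. They also treated almost self-dual lattices, in two ways: an exact identity on an auxiliary model \cite[Theorem 10.3.1]{LZ}, and an identity with a correction term on the parahoric model \cite[Theorem 10.5.1]{LZ}.

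For ramified extensions, Li--Liu \cite{LL} and Yao \cite{Yao} treated the exotic smooth models, and He--Li--Shi--Yang \cite{HLSY} the Kr\"amer models. For unramified extensions, Luo \cite{Luo} settled all maximal parahoric levels, following Cho \cite{Cho} and Cho--He--Zhang \cite{CHZ}. At Iwahori level, Cho--He--Lee--Zhang \cite{CHLZ} recently stated a conjecture and proved it for $n=2$. On the Kr\"amer and parahoric models, the analytic side has to be corrected by values of other local densities. The formulation for deeper level and for weighted cycles is among the open problems listed in the introduction of \cite{Luo}.

In this paper we give integral models of the special divisors for all Schwartz functions at once, and we show that they satisfy the identity in its uncorrected form.

\subsection{The local Kudla--Rapoport formula at arbitrary level}
Let $p$ be odd, let $F_0/\mathbb Q_p$ be finite, and let $F/F_0$ be any quadratic field extension. Let $V$ be any hermitian space of dimension $n\ge1$, and let $\BV$ be the other hermitian space of that dimension. For an integral lattice $\Lambda\subset V$ (\S\ref{ss:lat}) put
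\[
K_\Lambda=\{g\in \U(V): g\Lambda=\Lambda,\ g=1\text{ on }\Lambda^\vee/\Lambda\}.
\]
These groups form a basis of neighborhoods of $1$. We call $\Lambda$ \emph{adapted} to a Schwartz function $\varphi\in\sS(V^r)$ if $\varphi$ is supported on $(\Lambda^\vee)^r$ and invariant under $\Lambda^r$. Every sufficiently small lattice is adapted to $\varphi$.

Let $V^-$ be $V$ with its form negated, and write $\Lambda^-$ for $\Lambda$ viewed in $V^-$. The space $\BV\oplus V^-$ is the space of special quasi-homomorphisms of a formally smooth Rapoport--Zink space $\CN$ of signature $(1,2n-1)$. We define $\CM_\Lambda$ as the normalization of the primitive part (\S\ref{ss:prim}) of the Kudla--Rapoport cycle $\CZ(\Lambda^-)\subset\CN$. It is flat of relative dimension $n-1$. Its points in characteristic $0$ are those of the Rapoport--Zink space for $V$ of level $K_\Lambda$ (Proposition \ref{prop:points}).

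For $0\ne x\in\BV$ and $\mu\in\Lambda^\vee/\Lambda$, view $\mu$ in $V^-$ and let $\CZ_\Lambda(x,\mu)$ be the pullback of $\CZ(x+\mu)$ to $\CM_\Lambda$. It is a Cartier divisor. If $\Lambda$ is adapted to $\varphi\in\sS(V)$, put
\begin{equation}\label{eq:Z}
\CZ_\Lambda(x,\varphi)=\sum_{\mu\in\Lambda^\vee/\Lambda}\varphi(\mu)\,\CZ_\Lambda(x,\mu).
\end{equation}
If $\bx=(x_1,\dots,x_n)$ is a basis of $\BV$ and $\Lambda$ is adapted to $\varphi\in\sS(V^n)$, put
\begin{equation}\label{eq:Int}
\Int_\Lambda(\bx,\varphi)=\sum_{\mu\in(\Lambda^\vee/\Lambda)^n}\varphi(\mu)\,
\chi\bigl(\CM_\Lambda,\CO_{\CZ_\Lambda(x_1,\mu_1)}\Lt\cdots\Lt\CO_{\CZ_\Lambda(x_n,\mu_n)}\bigr).
\end{equation}
For $\varphi=\varphi_1\otimes\cdots\otimes\varphi_n$, this is the intersection number of the divisors $\CZ_\Lambda(x_i,\varphi_i)$.

On the analytic side, let $\pDen(\varphi,T)$ be the central derivative of the weighted local density, and give $\U(V)$ the Siegel--Weil measure (\S\ref{ss:den}).

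\begin{theorem}[Kudla--Rapoport formula at arbitrary level]\label{thm:main}
Let $\varphi\in\sS(V^n)$ be any Schwartz function and let $\Lambda$ be adapted to it. For every basis $\bx$ of $\BV$, with Gram matrix $T$,
\[
\Int_\Lambda(\bx,\varphi)=\frac{\pDen(\varphi,T)}{\vol(K_\Lambda)}.
\]
\end{theorem}

For self-dual $\Lambda$ this is the theorem of Li--Zhang, or of Li--Liu if $F/F_0$ is ramified. For $F/F_0$ unramified, $\Lambda$ almost self-dual and $\varphi=\one_{\Lambda^n}$, it is \cite[Theorem 10.3.1]{LZ}. See Example \ref{ex}.

\subsection{The tower of integral models}
The definitions above involve the choice of $\Lambda$, and it is not evident that the models for different lattices map to one another. Our second theorem removes this choice.

\begin{theorem}\label{thm:tower}
\leavevmode
\begin{enumerate}
\item For integral lattices $\Lambda\subset\Lambda'$, there is a unique morphism $\CM_\Lambda\to\CM_{\Lambda'}$ which is the change of level on points in characteristic $0$. It is proper.
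\item If $\Lambda'$ is adapted to $\varphi\in\sS(V)$, then $\CZ_{\Lambda'}(x,\varphi)$ pulls back to $\CZ_\Lambda(x,\varphi)$.
\item The action of $(g,h)\in\U(V)\times\U(\BV)$ extends to isomorphisms $\CM_\Lambda\to\CM_{g\Lambda}$, which carry $\CZ_\Lambda(x,\varphi)$ to $\CZ_{g\Lambda}(hx,\varphi\circ g^{-1})$.
\item If $\Lambda$ is self-dual, then $\CM_\Lambda$ is the smooth Rapoport--Zink space $\CN(\BV)$, and $\CZ_\Lambda(x,\one_\Lambda)$ is the Kudla--Rapoport divisor $\CZ(x)$.
\end{enumerate}
\end{theorem}

We therefore have one divisor $\CZ(x,\varphi)$ on the tower, linear in $\varphi\in\sS(V)$. It is the only linear extension of the Kudla--Rapoport divisors that satisfies the cancellation law (Proposition \ref{prop:unique}). The two theorems together have a consequence for the original divisors.

\begin{corollary}\label{cor:hecke}
Let $\Lambda_1,\dots,\Lambda_n\subset V$ be self-dual lattices in arbitrary relative position. Let $\Lambda=\bigcap_i\Lambda_i$, and let $f_i:\CM_\Lambda\to\CM_{\Lambda_i}=\CN(\BV)$ be the transition maps. Then
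\[
\chi\bigl(\CM_\Lambda,\CO_{f_1^*\CZ(x_1)}\Lt\cdots\Lt\CO_{f_n^*\CZ(x_n)}\bigr)
=\frac{\pDen(\one_{\Lambda_1\times\cdots\times\Lambda_n},T)}{\vol(K_\Lambda)}.
\]
\end{corollary}

\begin{remark}
At parahoric level our models and divisors differ in general from those of \cite{HLSY,Luo,CHLZ}, and we do not compute the intersection numbers studied there. Corollary \ref{cor:hecke} is in the spirit of a conjecture of Howard \cite{How}. That conjecture concerns Hecke correspondences on $\CN(\BV)$ itself, and we make no claim about it. We do not treat $p=2$.
\end{remark}

\subsection{Strategy of the proofs}
We deduce Theorem \ref{thm:main} from the self-dual case \cite{LZ,LL} in dimension $2n$. The geometric point is that special cycles stay flat up to the middle codimension, which is exactly the range needed to reach every lattice in $V$. Both sides of the self-dual formula then decompose over the integral lattices containing $\Lambda$, and the terms match one by one.

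The idea of restricting special divisors from a larger self-dual lattice is not ours. For orthogonal groups it is used to define integral models in \cite{AGHM} and \cite{HM}, and the latter also proves flatness of special cycles of small codimension. With a complement of rank one, it underlies \cite[Theorem 10.3.1]{LZ} and the orthogonal formulas of Zhu \cite{Zhu} and He--Zhang--Zhu \cite{HZZ}. The decomposition of a density into primitive densities is classical; see \cite{CY}.

Theorem \ref{thm:tower} needs a different argument. Enlarging $\Lambda$ by one step replaces a Tate lattice by a Kneser neighbor. A priori this operation is defined only after a blow-up. We perform it universally, over a single special divisor in a Rapoport--Zink space of large dimension. There the supersingular locus is too small to support an exceptional divisor. This gives the relation between special divisors, and that relation in turn forces the blow-up to be trivial.

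\subsection{The structure of the paper}
In \S\ref{s:KR} we recall the smooth Rapoport--Zink spaces and prove the flatness result. The analytic side is treated in \S\ref{s:den}, and the models $\CM_\Lambda$ are described in \S\ref{s:models}. Theorem \ref{thm:main} is proved in \S\ref{s:proof} and Theorem \ref{thm:tower} in \S\ref{s:level}.

\subsection{Notation on hermitian lattices}\label{ss:lat}
Let $q$ and $q_F$ be the sizes of the residue fields of $F_0$ and $F$. Let $\pi$ be a uniformizer of $F$, chosen with $\pi^2\in F_0$. The different $\fd$ of $F/F_0$ is $O_F$ or $\pi O_F$. Hermitian spaces are nondegenerate, and their direct sums are orthogonal.

The dual of a lattice $L$ is $L^\vee=\{v\in L_F:(v,L)\subset\fd^{-1}\}$. We call $L$ \emph{integral} if $L\subset L^\vee$, \emph{self-dual} if $L=L^\vee$, and a \emph{vertex lattice} if $\pi L^\vee\subset L\subset L^\vee$. These are the conventions of \cite{LZ} and \cite{LL}. Let $H$ be the self-dual hyperbolic plane.

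Rescaled by a generator of $\fd$, a self-dual lattice is a unimodular hermitian or skew-hermitian module over a local ring containing $\frac12$. The classification \cite{Jac} and Witt's extension theorem \cite{Fir} therefore give the following.

\begin{lemma}\label{lem:witt}
Two self-dual lattices $L,L'$ of the same rank are isometric. Every isometry from a saturated submodule of $L$ onto a saturated submodule of $L'$ extends to an isometry $L\to L'$.
\end{lemma}

For an integral lattice $\Lambda\subset V$, define its \emph{double}
\[
\Lambda^\sharp=\{(v,u)\in V\oplus V^-: v,u\in\Lambda^\vee,\ v-u\in\Lambda\}.
\]
It is integral and contains $\Lambda\oplus\Lambda^-$ with index $[\Lambda^\vee:\Lambda]$. So it is self-dual. We have $\Lambda^\sharp\cap V^-=\Lambda^-$, and the stabilizer of $\Lambda^\sharp$ in $\U(V)$ is $K_\Lambda$. By Lemma \ref{lem:witt}, the map $g\mapsto g\Lambda^\sharp$ is a bijection
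\begin{equation}\label{eq:orbit}
\U(V)/K_\Lambda\xrightarrow{\ \sim\ }\{L\subset V\oplus V^-\text{ self-dual}: L\cap V^-=\Lambda^-\}.
\end{equation}

\subsection{Notation on formal schemes}
Let $\breve F$ be the completed maximal unramified extension of $F$, with residue field $\bar k$. All formal schemes are separated and locally formally of finite type over $\Spf O_{\breve F}$. Flat means flat over $O_{\breve F}$. We write $\CS(\Ob)$ for the union of the sets $\CS(O_K)$, where $K$ runs over the finite extensions of $\breve F$ in a fixed algebraic closure.

We use the following standard facts; see \cite[\S\S2.4, 7.1]{dJ} and \cite[\S1.2]{Con}. If $\Spf A\subset\CS$ is open, then $A$ is excellent, and $A[1/\pi]$ is a Jacobson ring whose maximal ideals have residue fields finite over $\breve F$. Normalization is finite and commutes with localization and completion. A $p$-divisible group over $\Spf A$ extends uniquely to $\Spec A$, and so do homomorphisms.

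If $\CS$ is flat, every closed point is the specialization of a point of $\CS(\Ob)$. If $\CS$ is also reduced, the only closed formal subscheme containing $\CS(\Ob)$ is $\CS$. We refer to this last fact as \emph{density}.

\section{Kudla--Rapoport cycles}\label{s:KR}

\subsection{Rapoport--Zink spaces $\CN(\BW)$}\label{ss:RZ}
Let $\CE$ be the canonical lifting of signature $(0,1)$, with its principal polarization (it is $\bar{\CE}$ in \cite{LZ}), and let $\BE$ be its special fiber. For a hermitian lattice $M$, give $\CE\otimes M$ the quasi-polarization that induces the given form on $\Hom_{O_F}(\CE,\CE\otimes M)=M$. For a hermitian space we use the same notation, up to quasi-isogeny.

Let $\BW$ be a hermitian space of dimension $N$ such that the other space of dimension $N$ contains a self-dual lattice. For even $N$ this means that $\BW$ is nonsplit. The formal scheme $\CN=\CN(\BW)$ parameterizes tuples $(X,\iota,\lambda,\rho)$. Here $X$ is a formal $O_{F_0}$-module of relative height $2N$, $\iota$ is an $O_F$-action of signature $(1,N-1)$, and $\lambda$ is a compatible quasi-polarization. The framing $\rho$ is a quasi-isogeny to $\BE\otimes\BW$ modulo $\pi$ that respects $\iota$ and $\lambda$.

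If $F/F_0$ is unramified, $\lambda$ must be principal \cite[\S2.1]{LZ}. If it is ramified, $\pi^2\lambda$ must be a polarization with kernel $X[\pi]$, and the wedge and spin conditions are imposed \cite[\S3]{RSZ}, \cite[\S2.1]{LL}. The spin condition asks that $\iota(\pi)$ be nonzero on $\Lie X$ at every geometric point.

For a subset $M\subset\BW$, let $\CZ(M)$ be the locus where all elements of $M$ lift to homomorphisms $\CE\to X$. The group $\U(\BW)$ acts on $\CN$, and $g\CZ(M)=\CZ(gM)$. We quote from \cite[\S2]{LZ} and \cite[\S2]{LL}:
\begin{itemize}
\item $\CN$ is formally smooth of relative dimension $N-1$;
\item $\CZ(y)$ is a (possibly empty) Cartier divisor for $y\ne0$;
\item $\CZ(L)$ is a proper scheme if $L$ is a lattice of rank $N$.
\end{itemize}

\subsection{Tate lattices}\label{ss:tate}
By a \emph{framed module} over $O_K$ we mean a tuple $(X,\iota,\lambda,\rho)$ over $O_K$, where $\lambda$ is any compatible quasi-polarization and the signature is prescribed only on $\Lie X\otimes K$. Its \emph{Tate lattice} is the hermitian lattice
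\[
T(X)=\Hom_{O_F}(T_p\CE,T_pX).
\]
After enlarging $K$, every lattice in $T(X)_F$ is the Tate lattice of a unique framed module with a compatible quasi-isogeny to $X$. At a point of $\CZ(M)$, the span of $M$ embeds isometrically in $T(X)_F$.

\begin{lemma}\label{lem:family}
\leavevmode
\begin{enumerate}
\item A framed module over $O_K$ is a point of $\CN$ if and only if $T(X)$ is self-dual.
\item Let $X$ be a $p$-divisible group with $O_F$-action and framing over a reduced flat formal scheme $\CS$. If its fiber at every point of $\CS(\Ob)$ belongs to $\CN$, then $X$ defines a morphism $\CS\to\CN$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The condition on $\lambda$ can be read off from the Tate module, where it is self-duality. The conditions on $\Lie X$ hold over $O_K$ because the local model they define is the closure of its generic fiber; in the ramified case see \cite[\S3]{RSZ}.

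(2) The spin condition is open and holds at all closed points. The remaining conditions are closed; for the one on $\lambda$ this is \cite[Proposition 2.9]{RZ}. They hold by density.
\end{proof}

We also record an observation about a homomorphism $f:\CE\to X$ over an $O_{\breve F}$-scheme. The locus where $f$ is divisible by $\pi^r$ is the vanishing locus of $f|_{\CE[\pi^r]}$. In characteristic $0$ these group schemes are \'etale. Hence:
\begin{equation}\label{eq:clopen}
\text{after inverting $\pi$, this locus is the open and closed subscheme where $f\in\pi^rT(X)$.}
\end{equation}

\subsection{The Bruhat--Tits stratification}\label{ss:BT}
For the rest of \S\ref{s:KR}, let $N$ be even. The following facts are due to Vollaard--Wedhorn \cite{VW} and Kudla--Rapoport \cite{KR1} in the unramified case, and to Wu \cite{Wu} in the ramified case. See \cite[\S2.7]{LZ} and \cite[\S2.3]{LL}.
\begin{itemize}
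\item For $z\in\CN(\bar k)$, the set $P(z)=\{y\in\BW:z\in\CZ(y)\}$ is a vertex lattice.
\item The locus where $P(z)$ is a given lattice is a finite disjoint union of Deligne--Lusztig varieties of Coxeter type. It is therefore affine \cite[Corollary 2.8]{Lus}.
\item $\CN^\red$ has pure dimension $N/2-1$. Each irreducible component is attached to a vertex lattice $P$ such that $P^\vee/P$ is hermitian of dimension $N-1$ (unramified case), or nonsplit quadratic of dimension $N$ (ramified case). The component meets $\CZ(P')$ for every vertex lattice $P'\supset P$.
\end{itemize}

Let $X_1,X_2$ be formal $O_{F_0}$-modules over $\bar k$ with quasi-isogenies to $\BE\otimes\BW$, and let $D_1,D_2$ be their relative Dieudonn\'e lattices. Define $\delta(X_1,X_2)$ as the length of $(D_1+D_2)/(D_1\cap D_2)$. This is a metric. An isogeny of degree $q^j$ compatible with the framings gives distance $j$.

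\begin{lemma}\label{lem:far}
Every irreducible component of $\CN^\red$ contains two points at distance at least $N-4$.
\end{lemma}

\begin{proof}
The space $P^\vee/P$ has Witt index $N/2-1$. Choose two maximal totally isotropic subspaces meeting in $0$. They give vertex lattices $P_1,P_2\supset P$ with $[P_i^\vee:P_i]=q^2$ and $[P_1+P_2:P_1\cap P_2]=q_F^{N-2}$. Thus $\delta(\BE\otimes P_1,\BE\otimes P_2)\ge N-2$.

Let $X_i$ be a point of the component lying on $\CZ(P_i)$. Comparing polarizations, the isogeny $\BE\otimes P_i\to X_i$ has degree $[P_i^\vee:P_i]^{1/2}=q$. Now apply the triangle inequality.
\end{proof}

\subsection{Flatness up to the middle codimension}\label{ss:flat}
Fix $z_0\in\CN(\bar k)$ and let $R$ be its complete local ring. We regard closed formal subschemes of $\CN$ as closed subschemes of $\Spec R$. Let $\Sigma\subset\Spec R$ be defined by $\CN^\red$. It lies in $\{\pi=0\}$ and has dimension $N/2-1$.

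Let $U\subset\BW$ be a nondegenerate subspace of dimension $m$, and let $M$ be a lattice in $U$. The stabilizer $\Gamma$ of $z_0$ in $\U(U^\perp)$ is open. It acts on $\Spec R$ and preserves $\CZ(M)$.

\begin{lemma}\label{lem:sym}
Let $S\subset\CZ(M)\subset\Spec R$ be an irreducible closed subset with finite $\Gamma$-orbit. If $S\subset\CZ(y)$ for some $y\notin U$, then $S\subset\Sigma$.
\end{lemma}

\begin{proof}
The vectors $y'$ with $S\subset\CZ(y')$ form an $O_F$-module. Its span is $U\oplus W'$ with $0\neq W'\subset U^\perp$. The subspace $W'$ is stable under a subgroup of finite index in $\Gamma$. Such a subgroup contains all $j$-th powers for some $j\geq1$, so it is open.

Hence $W'$ is stable under the Lie algebra of $\U(U^\perp)$, which spans $\mathrm{End}_F(U^\perp)$. So $W'=U^\perp$, and $S\subset\CZ(L)$ for a lattice $L$ of rank $N$. Since $\CZ(L)$ is a scheme, its support in $\Spec R$ lies in $\Sigma$.
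\end{proof}

\begin{proposition}\label{prop:flat}
Suppose that $m\le N/2$.
\begin{enumerate}
\item At each point of $\CZ(M)$, the local equations of the divisors attached to a basis of $M$, together with $\pi$, form a regular sequence. In particular $\CZ(M)$ is flat of relative dimension $N-1-m$.
\item For $\Spf A\subset\CZ(M)$ open, the ring $A[1/\pi]$ is regular.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We claim that an irreducible closed subset $S\subset\CZ(M)\cap\{\pi=0\}$ with $S\not\subset\Sigma$ has dimension at most $N-1-m$. This is clear for $m=0$.

For $m>0$, choose a nondegenerate hyperplane $U_1\subset U$ and a vector $y\in M\setminus U_1$. Let $S_1$ be an irreducible component of $\CZ(M\cap U_1)\cap\{\pi=0\}$ containing $S$. By induction $\dim S_1\le N-m$. Lemma \ref{lem:sym}, applied to $U_1$, shows that $S_1\not\subset\CZ(y)$. So $S\ne S_1$, and the claim follows.

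We also have $\dim\Sigma=N/2-1\le N-1-m$. So the $m+1$ elements in question cut out a subscheme of codimension $m+1$ in the regular local scheme $\Spec R$. They therefore form a regular sequence.

(2) A closed point of $\Spec A[1/\pi]$ comes from some $z\in\CZ(M)(O_K)$. By Grothendieck--Messing theory, a lift of $z$ to $\CN(O_K[\varepsilon])$ is determined by an $O_F$-linear map from the Hodge filtration of $X$ to $\Lie X$, compatible with $\lambda$.

After tensoring with $K$, this map splits according to the two $F_0$-embeddings of $F$, and by $\lambda$ either part determines the other. One part is a map $\Fil_0\to\Lie_0$ between spaces of dimensions $N-1$ and $1$. If the lift lies in $\CZ(M)$, this map kills the image of the Hodge filtration of $\CE\otimes M$. That image has dimension $m$, because $\CE\otimes M\to X$ is split up to isogeny by the nondegeneracy of $U$.

So the tangent space has dimension at most $N-1-m$. This is the dimension of $A[1/\pi]$ at the point.
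\end{proof}

\subsection{Primitive parts}\label{ss:prim}
Keep the assumption $m\le N/2$, and let $\Spf A\subset\CZ(M)$ be open. By \eqref{eq:clopen}, the lattice $T(X)\cap U$ is locally constant on $\Spec A[1/\pi]$. It is one of the finitely many integral lattices $M'\supset M$ of $U$.

The schematic closures in $\Spec A$ of the loci where $T(X)\cap U=M$ glue, because schematic closure commutes with flat base change. They define the \emph{primitive part} of $\CZ(M)$. Let $\CD(M)$ be its normalization. It is normal, flat, and finite over $\CN$.

\begin{lemma}\label{lem:prim}
\leavevmode
\begin{enumerate}
\item $\CD(M)(\Ob)$ is the set of points of $\CZ(M)(\Ob)$ with $T(X)\cap U=M$.
\item On affine opens, the map $\CO_{\CZ(M)}\to\bigoplus_{M'\supset M}\CO_{\CD(M')}$ becomes an isomorphism after inverting $\pi$.
\item Let $\CS$ be normal and flat. A morphism $\CS\to\CN$ that maps $\CS(\Ob)$ into $\CD(M)(\Ob)$ lifts uniquely to $\CD(M)$.
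\item For $y\notin U$, the pullback of $\CZ(y)$ to $\CD(M)$ is a Cartier divisor.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{prop:flat}(2), normalization changes nothing after inverting $\pi$. With \eqref{eq:clopen}, this gives (1) and (2).

In (3), the morphism factors through the primitive part by density. Locally it is a ring map $B\to C$ with $C$ normal. The normalization of $B$ lies in $B[1/\pi]$. Its image in $C[1/\pi]$ is integral over $C$, so it lies in $C$.

For (4), the complete local rings of $\CD(M)$ are domains, and their spectra map onto irreducible components of $\CZ(M)\subset\Spec R$. By flatness these components are not in $\Sigma$. By Lemma \ref{lem:sym} they are not in $\CZ(y)$.
\end{proof}

\section{Local densities}\label{s:den}

\subsection{Weighted local densities}\label{ss:den}
Give each hermitian space $W$ the Haar measure with $\vol(L)\vol(L^\vee)=1$. Give $\Herm_r(F)$ the Haar measure for which the matrices with entries in $\fd^{-1}$ have volume $1$.

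The Gram map $W^r\to\Herm_r(F)$ is a submersion over the nonsingular matrices. So for $\Phi\in\sS(W^r)$, the pushforward of $\Phi(w)\,dw$ has a locally constant density there. Write $\Den(\Phi,T)$ for its value at $T$. If $\Phi=\one_{L^r}$ with $L$ self-dual, this is the usual representation density.

Suppose that $r=\dim W$. Then there is a Haar measure on $\U(W)$, the \emph{Siegel--Weil measure}, such that
\begin{equation}\label{eq:SW}
\Den(\Phi,T)=\int_{\U(W)}\Phi(g^{-1}w)\,dg
\end{equation}
for every basis $w$ with Gram matrix $T$. It does not depend on $w$, since $\mathrm{GL}_r(F)$ scales $dw$ and $dT$ by the same character.

For any $W$, $\Phi$ and nonsingular $T$, there is a polynomial $\Den(X;\Phi,T)$ with
\[
\Den(q_F^{-k};\Phi,T)=\Den(\Phi\otimes\one_{(H^k)^r},T)\qquad(k\ge0).
\]
Indeed, $\Phi$ is invariant under an open subgroup of $\mathrm{GL}_r(O_F)$. So the right side is constant on a neighborhood of $T$ that does not depend on $k$. By Fourier inversion it equals $\int_B G(b)G_H(b)^k\,db$, where the compact set $B$ and the locally constant function $G$ do not depend on $k$. Here $G_H(b)$ is the Gauss integral of $H^r$, which is a nonnegative power of $q_F^{-1}$.

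We put
\[
\pDen(\Phi,T)=-\frac{d}{dX}\Big|_{X=1}\Den(X;\Phi,T).
\]

\begin{remark}
For $\varphi\in\sS(V^n)$, the Whittaker function of the standard Siegel--Weil section is $W_T(1,s,\varphi)=c\cdot\Den(q_F^{-s};\varphi,T)$. The constant $c\ne0$ comes from the Weil index and the choice of measures; compare \cite[Appendix]{Kud} and \cite[\S10]{KR2}. So Theorem \ref{thm:main} reads
\[
W_T'(1,0,\varphi)=c\cdot\vol(K_\Lambda)\cdot\Int_\Lambda(\bx,\varphi)\cdot\log q_F.
\]
\end{remark}

\subsection{The self-dual case}
In this notation, the theorems of Li--Zhang and Li--Liu take the same form.

\begin{theorem}[{\cite[Theorem 3.4.1]{LZ}, \cite[Theorem 2.7]{LL}}]\label{thm:input}
Let $\BW$ be nonsplit of dimension $2n$, and let $y_1,\dots,y_{2n}$ be a basis with Gram matrix $\mathbf T$. Then
\[
\chi\bigl(\CN(\BW),\CO_{\CZ(y_1)}\Lt\cdots\Lt\CO_{\CZ(y_{2n})}\bigr)
=\frac{\pDen(\one_{(H^n)^{2n}},\mathbf T)}{\vol(\U(H^n))}.
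\]
\end{theorem}

By \eqref{eq:SW}, the denominator is the density of representations of $H^n$ by itself.

\subsection{A cancellation law}
Fix $\mu=(\mu_1,\dots,\mu_n)\in(V^-)^n$. For an integral lattice $\Lambda\subset V$, put
\[
\varphi_{\Lambda,\mu}(v_1,\dots,v_n)=\prod_i\one_{\Lambda^\sharp}(v_i,\mu_i).
\]
This is the characteristic function of $\mu+\Lambda^n$ if $\mu\in(\Lambda^\vee)^n$, and it is zero otherwise.

Let $x_1,\dots,x_n$ be a basis of $V$ or of $\BV$, with Gram matrix $T$. Let $e=(e_1,\dots,e_n)$ be a basis of $\Lambda^-$. Write $\mathbf T_\Lambda$ for the Gram matrix of $(e_1,\dots,e_n,x_1+\mu_1,\dots,x_n+\mu_n)$.

\begin{proposition}\label{prop:cancel}
If $x_1,\dots,x_n$ is a basis of $\BV$, then
\[
\frac{\pDen(\one_{(H^n)^{2n}},\mathbf T_\Lambda)}{\vol(\U(H^n))}
=\sum_{\Lambda\subset\Lambda'\subset\Lambda'^\vee}\frac{\pDen(\varphi_{\Lambda',\mu},T)}{\vol(K_{\Lambda'})}.
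\]
\end{proposition}

\begin{proof}
At first we allow a basis of either space. Let $L_k=\Lambda^\sharp\oplus H^k\simeq H^{n+k}$. Let $\Phi_k$ be the characteristic function of those $f\in L_k^n$ which are a basis of a saturated submodule. Put
\[
d_\Lambda(k)=\Den(\Phi_k\otimes\one_{L_k^n},\mathbf T_\Lambda).
\]

Sort the isometric embeddings $\Lambda^-\to L_k$ by their saturation $\Lambda'^-$. A change of variables by $a\in\mathrm{GL}_{2n}(F)$ scales the measure on $(L_{k,F})^{2n}$ by $|\det a|_F^{2n+2k}$, and the measure on $\Herm_{2n}(F)$ by $|\det a|_F^{2n}$. Hence
\begin{equation}\label{eq:sat}
\Den(q_F^{-k};\one_{(H^n)^{2n}},\mathbf T_\Lambda)=\sum_{\Lambda\subset\Lambda'\subset\Lambda'^\vee}[\Lambda':\Lambda]^{-2k}d_{\Lambda'}(k).
\end{equation}

Next we factor $d_\Lambda(k)$. Let $(f,w)$ be a pair of $n$-tuples in $L_{k,F}$, where $f$ has nonsingular Gram matrix $S$. Write $w=fb+w'$ with $b\in M_n(F)$ and $w'\perp f$. Giving the Gram matrix of $(f,w)$ is the same as giving $S$, $b$ and the Gram matrix of $w'$. The Jacobians of these two changes of variables depend only on $S$, and not on $k$.

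So, up to a constant independent of $k$, $\mu$ and $T$, the number $d_\Lambda(k)$ is the integral of
\[
\Phi_k(f)\cdot\Den\bigl(w'\mapsto\one_{L_k^n}(fb+w'),\,T\bigr)
\]
over the tuples $f$ with the same Gram matrix $S$ as $e$. Here $b$ is defined by $\mu=eb$. By Lemma \ref{lem:witt}, every such $f$ in the support of $\Phi_k$ lies in $\U(L_k)e$. The second factor is therefore equal to its value at $f=e$, which is $\Den(q_F^{-k};\varphi_{\Lambda,\mu},T)$. We obtain
\begin{equation}\label{eq:fact}
d_\Lambda(k)=c_\Lambda(q_F^{-k})\,\Den(q_F^{-k};\varphi_{\Lambda,\mu},T),
\end{equation}
where $c_\Lambda(q_F^{-k})$ is a constant multiple of $\Den(\Phi_k,S)$. It does not depend on $\mu$ or $T$. It is a polynomial in $q_F^{-k}$, by the analogue of \eqref{eq:sat} for $n$-tuples and descending induction on $\Lambda$.

To compute $c_\Lambda(1)$, take $\mu=0$ and let $x$ be a basis of $\Lambda$. By \eqref{eq:SW}, the ratio $d_\Lambda(0)/\vol(\U(H^n))$ counts the self-dual lattices $L\subset V\oplus V^-$ that contain all $x_i$ and satisfy $L\cap V^-=\Lambda^-$. By \eqref{eq:orbit} and \eqref{eq:SW}, this count is
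\[
\sum_{g\in\U(V)/K_\Lambda}\varphi_{\Lambda,0}(g^{-1}x)=\frac{\Den(1;\varphi_{\Lambda,0},T)}{\vol(K_\Lambda)}\ne0.
\]
Thus $c_\Lambda(1)=\vol(\U(H^n))/\vol(K_\Lambda)$.

Finally let $x$ be a basis of $\BV$. Then $V$ does not represent $T$, so every $\Den(X;\varphi_{\Lambda',\mu},T)$ vanishes at $X=1$. Substitute \eqref{eq:fact} into \eqref{eq:sat} and differentiate at $X=1$.
\end{proof}

\section{Integral models at arbitrary level}\label{s:models}

\subsection{The models $\CM_\Lambda$}
The space $V\oplus V^-$ is split, so $\BW=\BV\oplus V^-$ is nonsplit of dimension $N=2n$. For an integral lattice $\Lambda\subset V$, we apply \S\ref{ss:prim} with $U=V^-$ and $m=n=N/2$, and put
\[
\CM_\Lambda=\CD(\Lambda^-).
\]
For $0\ne x\in\BV$, the pullback $\CZ_\Lambda(x,\mu)$ of $\CZ(x+\mu)$ depends only on $\mu$ modulo $\Lambda$. It is a Cartier divisor by Lemma \ref{lem:prim}(4).

If $\bx$ is a basis of $\BV$, then $\Lambda^-$ and the vectors $x_i+\mu_i$ span a lattice of rank $2n$. So the divisors $\CZ_\Lambda(x_i,\mu_i)$ meet in a proper scheme. This justifies the definitions \eqref{eq:Z} and \eqref{eq:Int}.

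\subsection{Points in characteristic $0$}
Let $\CP_V$ be the set of pairs $(Y,\eta)$, taken up to quasi-isogeny and enlargement of $K$. Here $Y$ is a framed module over some $O_K$ with framing object $\BE\otim\BV$, and $\eta:T(Y)_F\to V$ is an isometry. The group $\U(V)$ acts through $\eta$, and $\U(\BV)$ acts through the framing. The quotient of $\CP_V$ by a compact open subgroup of $\U(V)$ is the set of classical points of the Rapoport--Zink space of that level; compare \cite[Chapter 5]{RZ}.

\begin{proposition}\label{prop:points}
There is a bijection $K_\Lambda\backslash\CP_V\simeq\CM_\Lambda(\Ob)$. It sends $(Y,\eta)$ to the framed module quasi-isogenous to $Y\times(\CE\otimes\Lambda^-)$ whose Tate lattice is $\Lambda^\sharp\subset V\oplus V^-$.
\end{proposition}

\begin{proof}
This framed module is a point of $\CM_\Lambda$, by Lemmas \ref{lem:family}(1) and \ref{lem:prim}(1).

Conversely, let $X\in\CM_\Lambda(\Ob)$. The homomorphism $\CE\otimes\Lambda^-\to X$ and its adjoint decompose $X$, up to quasi-isogeny, as an orthogonal product $Y\times(\CE\otimes\Lambda^-)$. The factor $Y$ is unique, has signature $(1,n-1)$, and is framed by $\BE\otimes\BV$.

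By Lemma \ref{lem:witt}, the identity of $\Lambda^-$ extends to an isometry $T(X)\to\Lambda^\sharp$. Its restriction to $T(Y)_F$ is the required $\eta$. It is unique up to $K_\Lambda$.
\end{proof}

Under this bijection, $(Y,\eta)$ lies on $\CZ_\Lambda(x,\mu)$ exactly when $x$ lifts to a quasi-homomorphism $\CE\to Y$ and $\eta(x)\in\mu+\Lambda$. Thus $\CZ_\Lambda(x,\varphi)$ is an integral version of Kudla's weighted special divisor.

\begin{example}\label{ex}
Let $\Lambda$ be self-dual, so that $\Lambda^\sharp=\Lambda\oplus\Lambda^-$. By Lemmas \ref{lem:family}(2) and \ref{lem:prim}(3), the rule $Y\mapsto Y\times(\CE\otimes\Lambda^-)$ defines a morphism $\CN(\BV)\to\CM_\Lambda$. By density, the projector onto $\BE\otimes V^-$ lifts to an endomorphism over $\CM_\Lambda$, and its kernel defines the inverse morphism. Clearly $\CZ_\Lambda(x,0)$ corresponds to $\CZ(x)$. This proves Theorem \ref{thm:tower}(4).

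Now let $F/F_0$ be unramified and let $\Lambda^\vee/\Lambda$ have length one. Splitting off a self-dual summand of rank $n-1$ identifies $\CM_\Lambda$ with the regular divisor $\CZ(x_0)\subset\CN_{n+1}$ of \cite[\S10.2]{LZ}. Our $\CZ_\Lambda(x,0)$ is the divisor called $\CZ^\flat(x)$ there.
\end{example}

\section{Intersection numbers and the proof of the main theorem}\label{s:proof}

\subsection{A vanishing lemma}
Let $\CL_1,\dots,\CL_n$ be line bundles on a formal scheme $\CS$, with maps $\CL_i\to\CO_\CS$. Let $I$ be the sum of their images, and assume that $I$ defines a proper scheme $Z$. For a coherent sheaf $\CG$, let $\chi(\CG)$ be the Euler characteristic of the Koszul complex
\[
K=\CG\otimes\textstyle\bigwedge^\bullet\mathcal F,\qquad \mathcal F=\bigoplus_i\CL_i.
\]
It is additive in $\CG$. The next lemma is a global form of an argument of Serre \cite[Chapter IV.A]{Ser}.

\begin{lemma}\label{lem:kos}
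Suppose that the completed stalks of $\CG$ at closed points have dimension at most $d$.
\begin{enumerate}
\item If $d<n$, then $\chi(\CG)=0$.
\item If $d\le n$, then $\chi(\CG\otimes\CL_0)=\chi(\CG)$ for every line bundle $\CL_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The homology of $K$ is killed by $I$, so we may complete along $Z$. Filter $K$ by $F^jK_i=I^{j-i}\CG\otimes\bigwedge^i\mathcal F$. The associated graded complex is the Koszul complex of $\mathrm{gr}_I\CG$, a finitely generated graded module over $\mathrm{Sym}(\mathcal F|_Z)$. Its homology is finitely generated and killed by $\mathcal F$, so it vanishes in large degree. By completeness, $F^jK$ is acyclic for $j\gg0$.

For $a\in\mathbb Z^{n+1}$ put $\CL^a=\bigotimes_{i=0}^n\CL_i^{a_i}$, and let
\[
Q(j,a)=\chi(\CS,\CG/I^j\CG\otimes\CL^a).
\]
Let $\Delta_i$ be the difference operator that subtracts from a function its value at the point where $j$ is lowered by $1$ and $a_i$ is raised by $1$. Computing with $K/F^jK$, we get
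\[
\chi(\CG\otimes\CL^a)=\Delta_1\cdots\Delta_nQ(j,a)\qquad(j\gg0).
\]

The module $\mathrm{gr}_I\CG$ defines a coherent sheaf on the proper scheme $\mathrm{Proj}\,\mathrm{Sym}(\mathcal F|_Z)$, with support of dimension at most $d-1$. By Snapper's theorem \cite[Chapter I]{Kle}, the difference $Q(j+1,a)-Q(j,a)$ is a polynomial in $(j,a)$ of total degree at most $d-1$ for $j\ge j_0$. By the projection formula, $j_0$ does not depend on $a$. By the same theorem, $Q(j_0,a)$ is a polynomial of degree at most $d$.

So for $j\geq j_0$ the function $Q$ is a polynomial of total degree at most $d$. Its $n$-fold difference is zero if $d<n$, and constant if $d\le n$.
\end{proof}

For effective Cartier divisors $D,D'$ we have the exact sequence $0\to\CO_D(-D')\to\CO_{D+D'}\to\CO_{D'}\to0$. Part (2) therefore shows that the intersection number of $n$ effective Cartier divisors on $\CM_\Lambda$, meeting in a proper scheme, is additive in each divisor.

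\subsection{The proof of Theorem \ref{thm:main}}
Fix $\bx$ and $\mu\in(V^-)^n$, and put $y_i=x_i+\mu_i$. Let $\Lambda$ be any integral lattice. We apply Lemma \ref{lem:kos} on $\CS=\CZ(\Lambda^-)$, with $\CL_i=\CO(-\CZ(y_i))|_\CS$.

Let $e_1,\dots,e_n$ be a basis of $\Lambda^-$. By Proposition \ref{prop:flat}(1), the derived tensor product of the sheaves $\CO_{\CZ(e_i)}$ is $\CO_{\CZ(\Lambda^-)}$. So Theorem \ref{thm:input} and Proposition \ref{prop:cancel} give
\begin{equation}\label{eq:A}
\chi(\CO_{\CZ(\Lambda^-)})=\sum_{\Lambda\subset\Lambda'\subset\Lambda'^\vee}\frac{\pDen(\varphi_{\Lambda',\mu},T)}{\vol(K_{\Lambda'})}.
\end{equation}

By Lemma \ref{lem:prim}(2), the kernel and cokernel of
\[
\CO_{\CZ(\Lambda^-)}\to\bigoplus_{\Lambda'}\CO_{\CM_{\Lambda'}}
\]
are locally killed by a power of $\pi$. By Proposition \ref{prop:flat}(1), their completed stalks have dimension at most $n-1$. Lemma \ref{lem:kos}(1) then gives
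\begin{equation}\label{eq:B}
\chi(\CO_{\CZ(\Lambda^-)})=\sum_{\Lambda\subset\Lambda'\subset\Lambda'^\vee}\chi(\CO_{\CM_{\Lambda'}}).
\end{equation}

Both sums are finite, their terms do not depend on $\Lambda$, and both identities hold for every $\Lambda$. Descending induction on $\Lambda$ now yields
\[
\chi(\CO_{\CM_\Lambda})=\frac{\pDen(\varphi_{\Lambda,\mu},T)}{\vol(K_\Lambda)}.
\]
For $\mu\in(\Lambda^\vee)^n$, the left side is the Euler characteristic in \eqref{eq:Int}, by the projection formula for the finite morphism $\CM_\Lambda\to\CN$. On the right side, $\varphi_{\Lambda,\mu}=\one_{\mu+\Lambda^n}$. Multiply by $\varphi(\mu)$ and sum over $\mu\in(\Lambda^\vee/\Lambda)^n$. \qed

\section{Change of level}\label{s:level}

\subsection{The neighbor morphism}
Let $\BW$ be any nonsplit space of even dimension $N$. Let $u\in\BW$ satisfy $0\ne(u,u)\in O_{F_0}$, and put $e=\pi u$.

Consider a point $X\in\CZ(e)(\Ob)$ whose Tate lattice $L$ does not contain $u$. Put
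\[
L_0=\{v\in L:(v,u)\in\fd^{-1}\},\qquad L'=L_0+O_Fu.
\]
The lattice $L_0=(L+O_Fu)^\vee$ has index $q_F$ in both $L$ and $L'$. Since $L'$ is integral, it is self-dual. By Lemma \ref{lem:family}(1), $L'$ defines a point $X'\in\CZ(u)(\Ob)$, which we call the \emph{neighbor} of $X$.

The module with Tate lattice $L_0$ maps to both $X$ and $X'$ by isogenies of degree $q_F\le q^2$. Therefore
\begin{equation}\label{eq:near}
\delta(X_{\bar k},X'_{\bar k})\le4.
\end{equation}

\begin{proposition}\label{prop:nb}
Let $\CS$ be normal and flat. Let $f:\CS\to\CZ(e)$ be a morphism such that $u\notin T(X)$ at every point of $\CS(\Ob)$.
\begin{enumerate}
\item There is a unique morphism $f':\CS\to\CZ(u)$ such that $f'(s)$ is the neighbor of $f(s)$ for all $s\in\CS(\Ob)$.
\item If $y\in\BW\setminus Fe$ and $(y,u)\in\fd^{-1}$, then
\begin{equation}\label{eq:dist}
f'^*\CZ(y)=\sum_{c\in O_F/\pi}f^*\CZ(y+cu).
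\end{equation}
That is, the ideal on the left is the product of the ideals on the right.
\end{enumerate}
\end{proposition}

\begin{proof}
Uniqueness follows from density.

\emph{Step 1: reductions.} Replace $\BW$ by $\BW\oplus H_F^k$ and $X$ by $X\times(\CE\otimes H^k)$. This commutes with passing to the neighbor, and it does not change the locus where a vector of $\BW$ lifts.

Suppose that $f'$ has been constructed for the larger space. By density, the projector onto $\BE\otimes H_F^k$ lifts over $\CS$ to the family defined by $f'$. By Lemma \ref{lem:family}(2), its kernel gives the required morphism to $\CN(\BW)$. So we may assume that $N\ge14$.

By Lemma \ref{lem:prim}(3), $f$ factors through $\CD(O_Fe)$. So we may also assume that $\CS=\Spf A$ is the preimage in $\CD(O_Fe)$ of an affine open subset of $\CN$.

\emph{Step 2: a modification on which the neighbor exists.} Over $\Spec A[1/\pi]$, the lattices $L\subset\pi^{-1}L'\subset\pi^{-2}L$ form local systems. They define an \'etale subgroup of $X[\pi^2]$. This is a section, over $\Spec A[1/\pi]$, of the projective $A$-scheme of finite locally free subgroups of $X[\pi^2]$.

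Let $B$ be the schematic closure of this section. It is reduced and flat, it is projective over $A$, and $B[1/\pi]=\Spec A[1/\pi]$. Let $\alpha:X\to X'$ be the quotient by the universal subgroup over $B$. That subgroup is $O_F$-stable by flatness.

On the formal completion $\widehat B$, give $X'$ the framing $\rho\circ\pi\circ\alpha^{-1}$. At each point of $\widehat B(\Ob)$ this is the neighbor of $X$. By Lemma \ref{lem:family}(2) and density, we obtain a morphism
\[
\nu:\widehat B\to\CZ(u).
\]

Let $B_s$ be the fiber over a closed point $s$ of $\CS$. The map $\nu$ is injective on $B_s(\bar k)$, because the two framings determine $\ker\alpha$. Every point of $B_s(\bar k)$ lifts to $\widehat B(\Ob)$. So by \eqref{eq:near}, any two points of $\nu(B_s)$ are at distance at most $8$.

Since $8<N-4$, Lemma \ref{lem:far} shows that the closed set $\nu(B_s)$ contains no irreducible component of $\CN^\red$. Hence
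\begin{equation}\label{eq:fiber}
\dim B_s\le N/2-2.
\end{equation}

\emph{Step 3: the relation on the modification.} Let $z_0\in\CN(\bar k)$ be the image of $s$. Use the notation $R,\Sigma,\Gamma$ of \S\ref{ss:flat}, with $U=Fe$. The base change $A_R$ of $A$ to $R$ is a finite product of normal complete local domains of dimension $N-1$. Let $\widetilde B$ be the normalization of $B\otimes_AA_R$. It is constructed canonically from $X$ and $e$, so $\Gamma$ acts on it.

Fix $y$ as in (2). Let $D_c$ be the preimage of $\CZ(y+cu)$ in $\widetilde B$. Let $D'\subset\widetilde B$ be the closed subscheme whose completion is $\nu^{-1}\CZ(y)$; it exists by Grothendieck's existence theorem. We claim that
\begin{equation}\label{eq:claim}
D'=\sum_cD_c.
\end{equation}

Both $e:\CE\to X$ and $\pi^2\alpha^{-1}:X'\to X$ are homomorphisms. So $D'$ and all $D_c$ lie in the preimage $E$ of $\CZ(\pi y)$. By Lemma \ref{lem:prim}(4), $E$ is nowhere dense, so they are all Cartier divisors.

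Inside $E$, the subscheme $D_c$ is the locus where $\pi y+ce$ is divisible by $\pi$. The subscheme $D'$ is the locus where $\alpha\circ(\pi y)$ is divisible by $\pi^2$. By \eqref{eq:clopen}, these are open and closed in $E[1/\pi]$, where they are defined by the conditions $y+cu\in L$ and $y\in L'$ respectively.

Since $(y+cu,u)\in\fd^{-1}$, we have $y+cu\in L$ if and only if $y+cu\in L_0$. So $y\in L'$ if and only if $y+cu\in L$ for some $c\in O_F/\pi$. This $c$ is unique because $u\notin L$. Thus \eqref{eq:claim} holds on $\widetilde B[1/\pi]$.

As $\widetilde B$ is normal, it remains to show that $E$ contains no prime divisor $C$ of $\widetilde B$ lying in $\{\pi=0\}$. Suppose that it does, and let $S$ be the image of $C$ in $\Spec R$. There are only finitely many prime divisors in $\{\pi=0\}$, so $S$ has finite $\Gamma$-orbit. Also $S\subset\CZ(e)\cap\CZ(\pi y)$. Lemma \ref{lem:sym} gives $S\subset\Sigma$, and so $\dim S\le N/2-1$.

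The morphism $\widetilde B\to\Spec A_R$ is proper and birational. By the dimension formula, $N-2$ is the sum of $\dim S$ and the dimension of the generic fiber of $C\to S$. By semicontinuity and \eqref{eq:fiber}, that fiber has dimension at most $N/2-2$. So $N-2\le N-3$, a contradiction. This proves \eqref{eq:claim}.

\emph{Step 4: the modification is trivial.} For $t\in B_s(\bar k)$, consider the vertex lattice $P(\nu(t))$ of \S\ref{ss:BT}. It is integral and contains $u$, so all of its elements $y$ satisfy $(y,u)\in\fd^{-1}$.

For $y\notin Fe$ with $(y,u)\in\fd^{-1}$, the relation \eqref{eq:claim} says that $y\in P(\nu(t))$ if and only if $y+cu\in P(z_0)$ for some $c$. This condition does not involve $t$. A lattice is generated by its elements outside the line $Fe$, so $P(\nu(t))$ is independent of $t$.

Thus $\nu$ maps the projective scheme $B_s^\red$ injectively into a single Bruhat--Tits stratum. That stratum is affine, so $B_s$ is finite.

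This holds for every closed point $s$. So $B\to\Spec A$ is finite and birational. It is an isomorphism, because $A$ is normal. Put $f'=\nu$. Then \eqref{eq:claim} is the identity \eqref{eq:dist} in every complete local ring of $\CS$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:tower}}
Part (4) was proved in Example \ref{ex}.

For (1) and (2), uniqueness follows from density. Every lattice between $\Lambda$ and $\Lambda'$ is integral, so we may assume that $\Lambda'/\Lambda$ has length one. The set $\Lambda'^-\setminus\Lambda^-$ is open, so it contains a vector $u$ with $(u,u)\ne0$. Then $\pi u\in\Lambda^-$ and $u\notin\Lambda^\sharp$.

Proposition \ref{prop:nb} therefore applies to $f:\CM_\Lambda\to\CZ(\pi u)$. For $L=\Lambda^\sharp$ we find
\[
L_0=\{(v,w)\in\Lambda^\sharp:w\in\Lambda'^\vee\},\qquad L'=L_0+\Lambda'^-=\Lambda'^\sharp.
\]
By Proposition \ref{prop:points}, the morphism $f'$ induces the projection $K_\Lambda\backslash\CP_V\to K_{\Lambda'}\backslash\CP_V$. By Lemma \ref{lem:prim}(3), it lifts to a morphism $\CM_\Lambda\to\CM_{\Lambda'}$.

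For $\mu\in\Lambda'^\vee$, take $y=x+\mu$ in \eqref{eq:dist}. This shows that $\CZ_{\Lambda'}(x,\mu)$ pulls back to
\[
\sum_{w\in\Lambda'/\Lambda}\CZ_\Lambda(x,\mu+w)=\CZ_\Lambda(x,\one_{\mu+\Lambda'}).
\]
Part (2) follows by linearity.

For properness, note that $(f,f'):\CM_\Lambda\to\CN\times\CN$ is finite, because $f$ is. By density, it factors through the locus where $\pi\rho^{-1}\rho'$ lifts to an isogeny $X'\to X$. That locus is closed in the scheme of finite subgroups of $X'$ of the appropriate order, so it is proper over the second factor. Hence $f'$ is proper, and so is $\CM_\Lambda\to\CM_{\Lambda'}$.

For (3), let $(h,g)$ act on $\BW=\BV\oplus V^-$, and so on $\CN$. It carries $\CZ(\Lambda^-)$ to $\CZ(g\Lambda^-)$, and $\CZ(x+\mu)$ to $\CZ(hx+g\mu)$. Since $(g\Lambda)^\sharp=(g,g)\Lambda^\sharp$, the induced map on points is the natural action on $\CP_V$. \qed

\begin{proof}[Proof of Corollary \ref{cor:hecke}]
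By Theorem \ref{thm:tower}, we have $f_i^*\CZ(x_i)=\CZ_\Lambda(x_i,\one_{\Lambda_i})$. Now use the additivity noted after Lemma \ref{lem:kos}, and Theorem \ref{thm:main}.
\end{proof}

\subsection{A characterization of the special divisors}
Let $z=(Y,\eta)\in\CP_V$, and let $x\in\BV$ be a vector that does not lift to a quasi-homomorphism $\CE\to Y$. The \emph{order} of a Cartier divisor at an $\Ob$-point is the valuation of a local equation there. Let $\ord_z(x,\varphi)$ be the order of $\CZ_\Lambda(x,\varphi)$ at $z$. By Theorem \ref{thm:tower}(2), it does not depend on the adapted lattice $\Lambda$.

For a hermitian space $U$, write $z\oplus U\in\CP_{V\oplus U}$ for the point $(Y\times(\CE\otimes U),\eta\oplus1)$.

\begin{proposition}\label{prop:unique}
The numbers $\ord_z(x,\varphi)$, for all $V$, form the unique family with the following properties.
\begin{enumerate}
\item They are linear in $\varphi\in\sS(V)$.
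\item If $\Lambda$ is self-dual, then $\ord_z(x,\one_\Lambda)$ is the order of $\CZ(x)$ at the point of $\CN(\BV)$ defined by $z$ and $\Lambda$.
\item \textup{(Cancellation law.)} For $u\in U$ and $\Phi\in\sS(V\oplus U)$,
\[
\ord_{z\oplus U}(x+u,\Phi)=\ord_z(x,\Phi(\,\cdot\,,u)).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Properties (1) and (2) follow from Theorem \ref{thm:tower}.

For (3), we may assume by linearity that $\Phi=\one_{\mu+\Lambda}\otimes\one_{\mu'+M}$, where $\Lambda\subset V$ and $M\subset U$ are integral, $\mu\in\Lambda^\vee$ and $\mu'\in M^\vee$. The double of $\Lambda\oplus M$ is $\Lambda^\sharp\oplus M^\sharp$. So if $X$ is the point of $\CM_\Lambda$ defined by $z$, then the point defined by $z\oplus U$ is $X\times(\CE\otimes M^\sharp)$.

If $(u,\mu')\in M^\sharp$, the vector $(x+\mu)+(u,\mu')$ lifts to this product exactly as far as $x+\mu$ lifts to $X$. Otherwise it is not a homomorphism even over $\bar k$. This proves (3).

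For uniqueness, apply (3) with $U=V^-$ and $\Phi=\one_{\Lambda^\sharp}$. For $\mu\in\Lambda^\vee$ it gives
\[
\ord_z(x,\one_{\mu+\Lambda})=\ord_{z\oplus V^-}(x+\mu,\one_{\Lambda^\sharp}).
\]
The right side is prescribed by (2), and the functions $\one_{\mu+\Lambda}$ span $\sS(V)$.
\end{proof}

\end{document}
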